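\documentclass[10pt,journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\def\x{\boldsymbol{x}}
\def\z{\boldsymbol{z}}
\def\cC{\mathcal C}
\def\cE{\mathcal E}
\def\cI{\mathcal I}
\def\cR{\mathcal R}
\def\cW{\mathcal W}
\def\cX{\mathcal X}
\def\cY{\mathcal Y}
\def\F{\mathbb F}
\def\one{\mathbf 1}
\def\SL{\mathrm{SL}}
\def\sd{\mathbin{\triangle}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\begin{document}
\title{The optimal error exponents of Slepian-Wolf coding and channel coding need not exist}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask whether the normalized logarithm of the least error probability of fixed-length codes converges as the block length grows. We show that it can diverge, both for Slepian-Wolf coding of a discrete memoryless source and for coding over a discrete memoryless channel. For every prime $p$ we construct a strictly positive source and channel, and an interval of rates, with the following property. The exponent of the best code of length $n$ exceeds a certain level by a fixed amount along a geometric progression of lengths, but for large $n$ it does not exceed that level unless $\log_p n$ is close to an integer. The rate of the best code with a given relative distance diverges in the same way for a translation-invariant metric. The proof shows that every good code carries an approximate action of a Kazhdan group on its coordinates.
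\end{abstract}

%%%%%%%%
\section{Introduction}

The least rate needed to describe a source to a decoder with side information was found by Slepian and Wolf \cite{SW}. Above this rate the error probability decays exponentially, and Csisz\'ar and K\"orner \cite{CK80} and Csisz\'ar \cite{Cs82} obtained bounds on the exponent. Kimura, Uyematsu, Kuzuoka and Watanabe \cite{KUKW} studied generalized complementary delivery networks, where the encoder observes the side information of every decoder. They identified the optimal exponent as a minimum of divergences, attained it by graph coloring, and pointed out that known Slepian-Wolf codes fall short of it. This leaves the question of the optimal exponent when the encoder does not observe the side information.

That question is closely tied to the reliability function of a discrete memoryless channel (DMC) \cite{AD,Chen}. The reliability function is known above the critical rate and in the limit of zero rate \cite{Gallager,SGB}. In between, it has been determined only in special cases (e.g.\ Barg and McGregor \cite{BM}, Dalai and Polyanskiy \cite{DP}). It has not even been known whether the function exists, that is, whether
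\begin{equation}\label{eq:seq}
 -\frac1n\log\,(\text{least error probability at length $n$ and rate $R$})
\end{equation}
converges. The usual superadditivity argument does not apply, since using a code twice doubles the length but does not square the error probability. For this reason the reliability function is defined by a limit superior, or both limits are carried along \cite{WM}. The convergence is recorded as unknown by Boche and Deppe \cite{BD} and, in 2026, by Shariat, Hoogsteder-Riera and Tomamichel \cite{SHT}.

We answer the question in the negative, for both channel coding and Slepian-Wolf coding (Theorem \ref{th:main}). The sequence \eqref{eq:seq} can diverge on a whole interval of rates, and for an open set of strictly positive channels and sources. The cause is arithmetic: the best performance is available only at lengths close, in ratio, to a power of a prescribed prime. The same construction gives a metric for which the asymptotic rate of codes with a given relative distance does not exist.

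The proof has three parts. First, we design a distance for which a finite quotient of the group $\SL_d(\F_q[T])$ yields a good code, whose length is the order of the quotient. Second, we show that \emph{every} code with nearly the same rate and distance, linear or not, determines permutations of its coordinates that approximately behave like left and right multiplication in such a quotient. This is the main step. Third, we show that such permutations exist only if the length is close to the order of a quotient. These orders cluster at the powers of the characteristic.

Several ingredients come from earlier work. Codes that copy symbols along an expander go back to Alon et al.\ \cite{ABNNR}. We combine the rank bounds of Haemers \cite{Haemers} and Frankl and Wilson \cite{FW} for several primes, as Alon \cite{Alon} and Alon and Lubetzky \cite{AL} did for zero-error capacity. Here they make a single distance function enforce many separate constraints. Our closed sets resemble the dense restrictions of G\"o\"os et al.\ \cite{GLMWZ}. The third part rests on the discovery of Kun and Thom \cite{KT}, based on \cite{Kun}, that almost automorphisms of an expanding approximate action of a Kazhdan group form a finite group up to small changes. Alekseev and Thom \cite{AT} proved a closely related structure theorem. We need a fixed error level and an estimate of the order of that group, so we give a full proof.

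Section \ref{sec:pre} collects the tools. Section \ref{sec:form} formulates the problem and states the main theorem. The source, the channel and the codes are constructed in Section \ref{sec:con}. Section \ref{sec:th} proves the direct and converse theorems, and Section \ref{sec:other} gives further consequences.

%%%%%%%%
\section{Preliminaries}\label{sec:pre}

\subsection{Basic definitions}

We write $\cI_n=\{1,\dots,n\}$. The indicator of a set $A$ is $\one_A$, and $\sd$ denotes symmetric difference. Logarithms are to base 2 unless a base is shown. The symbol $O(a)$ denotes a quantity whose absolute value is at most a constant times $a$.

A \emph{weight} on $\cX=\F_2^t$ is a function $\omega:\cX\to[0,\infty)$ with $\omega(0)=0$. For $\x\in\cX^n$ put $\omega(\x)=\sum_i\omega(x_i)$. The \emph{minimum distance} of a code $\cC\subseteq\cX^n$ is the least value of $\omega(\x+\x')$ over distinct $\x,\x'\in\cC$. A code is \emph{linear} if it is an $\F_2$-subspace.

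\subsection{Graphs and set maps}

\begin{lemma}[Caro and Wei, see \cite{AS}]\label{lem:cw}
Every finite graph has an independent set of size at least $\sum_v 1/(\deg v+1)$.
\end{lemma}

\begin{lemma}[cf.\ \cite{Haemers,FW,Alon}]\label{lem:fw}
Let $p$ be a prime. Call two members of $(\F_2^l)^k$ \emph{compatible} if their Hamming distance in each of the $k$ components is divisible by $p$. A pairwise incompatible family has at most $(l+1)^{pk}$ members.
\end{lemma}

\begin{IEEEproof}
For $v,v'\in\{0,1\}^l$, the element
\[
 1-\Bigl(\sum_j(v_j+v'_j-2v_jv'_j)\Bigr)^{p-1}
\]
of $\F_p$ is 1 if $p$ divides their Hamming distance, and 0 otherwise. It is a polynomial of degree less than $p$ in $v$, so the matrix of these elements has rank at most $(l+1)^p$. A pairwise incompatible family gives an identity submatrix of its $k$-th Kronecker power.
\end{IEEEproof}

\medskip
The next lemma says that a map which nearly preserves the sizes of intersections comes from a permutation. It is in the spirit of Farah \cite{Farah}, and the proof uses the linearity test of \cite{BLR,BCHKS}.

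\begin{lemma}\label{lem:perm}
Let $n_1\ge n/3$ be an integer. Suppose that a set $\Phi(A)\subseteq\cI_n$ is given for every $A\subseteq\cI_n$ with $|A|\le n_1$, and that
\[
 \bigl|\,|\Phi(A)\cap\Phi(A')|-|A\cap A'|\,\bigr|\le\zeta
\]
for all such $A,A'$. Then there is a permutation $\pi$ of $\cI_n$ with $|\Phi(A)\sd\pi^{-1}(A)|=O(\zeta)$ for all such $A$. The constant is absolute.
\end{lemma}

\begin{IEEEproof}
Partition $\cI_n$ into sets $P_1,P_2,P_3$ of size at most $n_1$. For every $A\subseteq\cI_n$ put $y(A)=\sum_j\one_{\Phi(A\cap P_j)}\in\mathbb Z^n$. The inner products $\langle y(A),y(A')\rangle$, and $\langle y(A),\one_{\Phi(A')}\rangle$ when defined, equal $|A\cap A'|+O(\zeta)$. Expanding the squares gives
\begin{align*}
 \|y(A)-\one_{\Phi(A)}\|^2&=O(\zeta)\qquad(|A|\le n_1),\\
 \|y(A)+y(A')-y(A\sd A')-2y(A\cap A')\|^2&=O(\zeta).
\end{align*}
Let $\bar\Phi(A)$ be the set of coordinates at which $y(A)$ is odd. Then $|\bar\Phi(A)\sd\Phi(A)|=O(\zeta)$ for $|A|\le n_1$, and for all $A,A'$
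\begin{equation}\label{eq:lin}
 |\bar\Phi(A)\sd\bar\Phi(A')\sd\bar\Phi(A\sd A')|=O(\zeta).
\end{equation}
Also $|\bar\Phi(A)|=|A|+O(\zeta)$, because the three sets $\Phi(A\cap P_j)$ have pairwise intersections of size at most $\zeta$.

Put $\phi_i(A)=-1$ if $i\in\bar\Phi(A)$, and $\phi_i(A)=1$ otherwise. For independent uniform $A,A'$, Fourier expansion gives
\[
 \mathbb E[\phi_i(A)\phi_i(A')\phi_i(A\sd A')]=\sum_D\hat\phi_i(D)^3\le\max_D\hat\phi_i(D).
\]
Let $D_i$ attain the maximum, and put $\Psi(A)=\{i:|A\cap D_i|\text{ is odd}\}$. Summing over $i$ and using \eqref{eq:lin}, we get $\mathbb E|\bar\Phi(A)\sd\Psi(A)|=O(\zeta)$. Now fix $A$ and average \eqref{eq:lin} over $A'$. Both $A'$ and $A\sd A'$ are uniform and $\Psi$ preserves $\sd$, so $|\bar\Phi(A)\sd\Psi(A)|=O(\zeta)$ for \emph{every} $A$. In particular $|\Psi(A)|=|A|+O(\zeta)$.

Average the last relation over a set that contains each point independently with probability $(1-\theta)/2$. This gives $\sum_i\theta^{|D_i|}=\theta n+O(\zeta)$. Taking $\theta=1/2$ and $\theta=1/4$, we obtain
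\[
 \sum_i\bigl(2^{-|D_i|}-\tfrac12\bigr)^2=O(\zeta).
\]
Hence all but $O(\zeta)$ of the $D_i$ are singletons. Let $A_0$ be the set of $j$ such that $\{j\}$ is none of the $D_i$. Then $|\Psi(A_0)|=O(\zeta)$, so $|A_0|=O(\zeta)$. For each $j\notin A_0$ choose $i$ with $D_i=\{j\}$ and set $\pi(i)=j$. Any extension of $\pi$ to a permutation satisfies $|\Psi(A)\sd\pi^{-1}(A)|\le|A_0|$.
\end{IEEEproof}

\subsection{Groups and expansion}\label{sec:groups}

Let $p$ be a prime, let $q$ be a power of $p$, and put
\[
 d=p^2,\qquad \mathcal O=\F_q[T],\qquad \Gamma=\SL_d(\mathcal O).
\]
Note that $d\ge4$. We use the following known facts.

\begin{lemma}\label{lem:facts}
\begin{enumerate}
\item $\Gamma$ is finitely presented (Rehmann and Soul\'e \cite{RS}).
\item $\Gamma$ has Kazhdan's property (T), being a lattice in $\SL_d(\F_q((T^{-1})))$ (see \cite[Ch.~1]{BHV}).
\item For every normal subgroup $H$ of finite index there is a nonzero ideal $I\subseteq\mathcal O$ such that $H$ contains the kernel of the surjection $\Gamma\to\SL_d(\mathcal O/I)$ and the image of $H$ consists of scalar matrices (Bass \cite{Bass}; Bass, Milnor and Serre \cite{BMS}).
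\end{enumerate}
\end{lemma}

Fix a finite presentation $\Gamma=\langle\Sigma_0\mid\cR_0\rangle$, and put $L=\sum_{s\in\Sigma_0}(2-s-s^{-1})$. Property (T) enters only through the next identity, in which $*$ is the linear extension of inversion.

\begin{lemma}[Ozawa \cite{Ozawa}]\label{lem:oz}
There are $\kappa>0$ and finitely many $a_j\in\mathbb R[\Gamma]$ such that $L^2-\kappa L=\sum_ja_j^*a_j$ in $\mathbb R[\Gamma]$.
\end{lemma}

\begin{lemma}\label{lem:orders}
The order of every finite quotient of $\Gamma$ lies in $[(1-2/q)p^k,\,p^k]$ for some integer $k$. The orders of the quotients $\SL_d(\mathcal O/(T^j))$, $j\ge1$, form a geometric progression with ratio $q^{d^2-1}$.
\end{lemma}

\begin{IEEEproof}
With $P$ ranging over the nonzero prime ideals,
\[
 |\SL_d(\mathcal O/I)|=|\mathcal O/I|^{d^2-1}\prod_{P\supseteq I}\ \prod_{i=2}^d\bigl(1-|\mathcal O/P|^{-i}\bigr).
\]
This proves the second claim. The Euler product for $\F_q[T]$ reads $\prod_P(1-|\mathcal O/P|^{-i})=1-q^{1-i}$, so the double product lies in $[1-2/q,1]$. By Lemma \ref{lem:facts}, a finite quotient of $\Gamma$ is the quotient of some $\SL_d(\mathcal O/I)$ by a group of scalars. The $d$-th power of each such scalar is 1, so this group is a $p$-group.
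\end{IEEEproof}

\medskip
Let $\Sigma_1,\Sigma_2$ be disjoint copies of $\Sigma_0$, and put $\Sigma=\Sigma_1\cup\Sigma_2$. Let $\cR$ consist of the two copies of $\cR_0$ and the commutators of a letter of $\Sigma_1$ with a letter of $\Sigma_2$. Assigning a permutation of $\cI_n$ to each letter defines a right action $i\mapsto iw$ of the free group on $\Sigma$. For $A\subseteq\cI_n$ and $k=1,2$ put
\[
 \partial_kA=\sum_{s\in\Sigma_k}|A\sd As|,\qquad c=\min\{1,\kappa/2\}.
\]

\begin{definition}[Model]
Such an action is an \emph{$\eta$-model of size $n$} if every word in $\cR$ moves at most $\eta n$ points and
\begin{equation}\label{eq:exp}
 \partial_kA\ge c\min\{|A|,n-|A|\}-\eta n\qquad(A\subseteq\cI_n,\ k=1,2).
\end{equation}
\end{definition}

\begin{lemma}\label{lem:zero}
If $\Gamma$ has a quotient of order $n$, then there is a $0$-model of size $n$.
\end{lemma}

\begin{IEEEproof}
Let $s\in\Sigma_1$ act on the quotient by $x\mapsto s^{-1}x$, and $s\in\Sigma_2$ by $x\mapsto xs$. These are commuting transitive actions of $\Gamma$. In each of them, $L$ is a positive semidefinite operator whose kernel consists of the constants. Its other eigenvalues are at least $\kappa$ by Lemma \ref{lem:oz}. Hence $\partial_kA=\langle L\one_A,\one_A\rangle\ge\kappa|A|(n-|A|)/n$.
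\end{IEEEproof}

\medskip
From now on, the constants in $O(\cdot)$ depend only on $\Gamma$, its presentation and the identity in Lemma \ref{lem:oz}.

%%%%%%%%
\section{Problem formulation}\label{sec:form}

Let $P_{XY}$ be a discrete memoryless source on finite alphabets $\cX\times\cY$, and let $W$ be a DMC from $\cX$ to $\cY$.

\begin{definition}[Slepian-Wolf code]
A code of length $n$ is a pair of maps $\varphi_n:\cX^n\to\cI_{M_n}$ and $\hat\varphi_n:\cI_{M_n}\times\cY^n\to\cX^n$. We write $e_n^{\rm s}(R)$ for the minimum of
\[
 \Pr\{\hat\varphi_n(\varphi_n(X^n),Y^n)\ne X^n\}
\]
over all codes with $M_n\le2^{nR}$.
\end{definition}

\begin{definition}[Channel code]
A code of length $n$ is a pair of maps $\cI_{M_n}\to\cX^n$ and $\cY^n\to\cI_{M_n}$. We write $e_n^{\rm c}(R)$ for the least average error probability over $W$ of a code with $M_n=\lceil2^{nR}\rceil$.
\end{definition}

\begin{definition}[Exponents at length $n$]
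\[
 E_n^{\rm s}(R)=-\frac1n\log e_n^{\rm s}(R),\qquad E_n^{\rm c}(R)=-\frac1n\log e_n^{\rm c}(R).
\]
\end{definition}

If $\varphi_n$ may also depend on $Y^n$, the first system is a generalized complementary delivery network with one decoder, and its exponent is given by the single-letter formula of \cite{KUKW}. Without this access the behavior is different.

\begin{theorem}[Main theorem]\label{th:main}
Let $p$ be a prime, $0<\gamma<1/2$ and $\Delta>0$. There exist a DMC $W$ with input alphabet $\cX=\F_2^t$ and all transition probabilities positive, and numbers $E_0$ and $R_0$ with $0<R_0<t-1$, such that the following holds with $P_{XY}(x,y)=2^{-t}W(y|x)$. For every $R\in[R_0,R_0+1]$, each of the sequences $E_n=E_n^{\rm c}(R)$ and $E_n=E_n^{\rm s}(t-R)$ satisfies:
\begin{enumerate}
\item $E_n\ge E_0+\Delta$ for every $n$ in an infinite geometric progression;
\item $E_n\le E_0$ for every sufficiently large $n$ such that $\log_pn$ is at distance at least $\gamma$ from the integers.
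\end{enumerate}
In particular,
\[
 \limsup_{n\to\infty}E_n-\liminf_{n\to\infty}E_n\ge\Delta.
\]
\end{theorem}

%%%%%%%%
\section{Code construction}\label{sec:con}

The construction depends on $\Gamma$, on a number $\varepsilon$ such that $1/\varepsilon\ge10$ is an integer, and on a scale $\lambda>0$. Let $\cW$ be a ball about the identity $\iota$ of the free group on $\Sigma$ that contains $\Sigma$ and $\cR$. Put $m=|\cW|$ and $\xi=\varepsilon^2/10$.

\subsection{The weight}

\noindent[Alphabet]
A symbol $z\in\cX=\F_2^t$, where $t=m(2\ell+\ell')$, consists of
\[
 \text{\emph{data blocks} }u_{w,\alpha}\in\F_2^{\ell}\quad(w\in\cW,\ \alpha\in\{0,1\}),\qquad
 \text{\emph{tags} }v_w\in\F_2^{\ell'}\quad(w\in\cW).
\]
The lengths $\ell,\ell'$ are fixed below. A symbol is \emph{regular} if all its tags are nonzero and $u_{\rho,0}=u_{\iota,0}$ for every $\rho\in\cR$.

\medskip\noindent[Tests]
We use a finite list of \emph{tests} $\tau$, to which we assign distinct primes $p_\tau>\sqrt{\ell'}$. For a symbol $z$ define the following bits:
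\begin{itemize}
\item $o_{w,\alpha}=1$ if and only if $u_{w,\alpha}=0$;
\item $\chi_{\tau,w}=1$ if and only if the Hamming weight of $v_w$ is a positive multiple of $p_\tau$.
\end{itemize}
The product of two of the primes exceeds $\ell'$. Hence, for each $w$, at most one $\tau$ has $\chi_{\tau,w}=1$. Each test has a score $g_\tau(z)$, as follows.
\begin{enumerate}
\item There is one \emph{null test}, with $g_\tau=0$.
\item There is one \emph{transport test} for each sign, each $\alpha,\alpha'\in\{0,1\}$, and each $w\in\cW$ and $s\in\Sigma\cup\{\iota\}$ with $ws\in\cW$. Its score is
\[
 g_\tau=\pm\bigl(\chi_{\tau,w}\,o_{w,\alpha}\,o_{ws,\alpha'}-\chi_{\tau,\iota}\,o_{\iota,\alpha}\,o_{s,\alpha'}\bigr).
\]
\item There is one \emph{expansion test} for each $k=1,2$. Its score is
\[
 g_\tau=\chi_{\tau,\iota}\Bigl(\sum_{s\in\Sigma_k}|o_{\iota,0}-o_{s,0}|-c\,o_{\iota,0}\Bigr)
 +\frac{|\Sigma|}{c}\sum_{s\in\Sigma_k}|\chi_{\tau,\iota}-\chi_{\tau,s}|.
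\]
\end{enumerate}
Let $N_t$ be the number of tests.

\medskip\noindent[Weight]
Put
\[
 f(z)=\frac12-o_{\iota,0}-o_{\iota,1}+\frac1\varepsilon\sum_\tau g_\tau(z).
\]
As a function of the bits, $f$ does not depend on $\ell$, $\ell'$ or the primes. We can therefore fix, before choosing these, an integer $B$ such that $|f|\le\varepsilon B$ always holds. Define
\begin{equation}\label{eq:weight}
 \omega(z)=\begin{cases}0&\text{if }z=0,\\ 3B+f(z)&\text{if $z$ is regular},\\ 2B&\text{otherwise.}\end{cases}
\end{equation}
The nonzero values lie in $[2B,4B]$, so $\omega(x+x')$ is a metric on $\cX$.

\medskip\noindent[Parameters]
Put $\ell'=8Bm\ell/\varepsilon$. By Bertrand's postulate the primes can be chosen no larger than $2^{N_t}\lceil\sqrt{\ell'}\rceil$. Put $r=(\ell'+1)^{\max_\tau p_\tau}$. Then $(\log r)/\ell\to0$ as $\ell\to\infty$. Fix a multiple $\ell$ of $2/\varepsilon$ so large that
\begin{equation}\label{eq:ell}
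 \varepsilon\ell\ge5,\qquad 3(N_t+2)(64r)^m\le2^{\xi\ell}.
\end{equation}
Finally put $R_0=(1/2-2\varepsilon)\ell$, which is an integer between $0$ and $t-1$.

\subsection{The source and the channel}

Let $\cY=\cX^2$, and define
\begin{equation}\label{eq:W}
 W(a,b\,|\,x)=\frac1Z\begin{cases}2^{-\lambda\omega(a+b)}&\text{if }x\in\{a,b\},\\ 2^{-8\lambda B}&\text{otherwise.}\end{cases}
\end{equation}
By translation invariance the normalizing constant $Z$ does not depend on $x$, and $1\le Z\le2^{2t}$. The source is $P_{XY}(x,y)=2^{-t}W(y|x)$. For large $\lambda$, both exponents are governed by minimum distance.

\begin{lemma}\label{lem:dist}
Let $0<R<t$, and let $E_n$ be either $E_n^{\rm c}(R)$ or $E_n^{\rm s}(t-R)$.
\begin{enumerate}
\item If some linear code of length $n$ with at least $2^{nR}$ words has minimum distance at least $\delta n$, then $E_n\ge\lambda\delta-3t$.
\item If every code of length $n$ with at least $2^{nR}$ words has minimum distance at most $\delta n$, then $E_n\le\lambda\delta+3t$.
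\end{enumerate}
\end{lemma}

\begin{IEEEproof}
1) For $x\ne x'$, an output $(a,b)$ either satisfies $\{a,b\}=\{x,x'\}$ or misses one of $x,x'$. Since $\omega\le4B$,
\[
 \sum_y\sqrt{W(y|x)W(y|x')}\le2^{2t-\lambda\omega(x+x')}.
\]
This also holds for $x=x'$. By the union and Bhattacharyya bounds, maximum likelihood decoding within any coset of the code errs with probability at most $2^{3tn-\lambda\delta n}$, for every word of the coset. For channel coding, use a subset of the code. For Slepian-Wolf coding, send the coset of $X^n$; there are at most $2^{n(t-R)}$ cosets.

2) A channel code has two messages whose codewords $\x,\x'$, possibly equal, are at distance at most $\delta n$. A Slepian-Wolf encoder has a preimage with at least $2^{nR}$ words, which contains distinct $\x,\x'$ at distance at most $\delta n$. In both cases the output $((x_i,x_i'))_{i=1}^n$ has probability at least $2^{-2tn-\lambda\delta n}$ under each of the two words. On this output the decoder errs for one of the two candidates, and each candidate has prior probability at least $2^{-tn}$.
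\end{IEEEproof}

\subsection{The codebook}\label{sec:book}

Suppose that a $0$-model of size $n$ is given.
\begin{enumerate}
\item Choose a linear map that sends a message in $\F_2^{n(R_0+1)}$ to blocks $U_{j,\alpha}\in\F_2^\ell$ and $V_j\in\F_2^{\ell'}$, where $j\in\cI_n$ and $\alpha\in\{0,1\}$. We require that, for every nonzero message, at most $(1/2-\varepsilon)n$ of the $2n$ blocks $U_{j,\alpha}$ vanish and at most $\varepsilon n/(8Bm)$ of the blocks $V_j$ vanish.
\item The $i$-th symbol of the codeword has $u_{w,\alpha}=U_{iw,\alpha}$ and $v_w=V_{iw}$.
\end{enumerate}
The map in Step 1 exists. By the union bound over messages and sets of vanishing blocks, a uniformly random linear map fails with probability at most
\[
 2^{n(R_0+1)}\bigl(2^{2n-(1/2-\varepsilon)\ell n}+2^{n-\ell n}\bigr)\le2\cdot2^{(3-\varepsilon\ell)n}<1.
\]
The result is a linear code with $2^{n(R_0+1)}$ words. Encoding and decoding are as in the proof of Lemma \ref{lem:dist}.

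%%%%%%%%
\section{Coding theorems}\label{sec:th}

\subsection{Direct theorem}

\begin{theorem}\label{th:direct}
If a $0$-model of size $n$ exists, then the code of Section \ref{sec:book} has minimum distance at least $(3B+\varepsilon/2)n$.
\end{theorem}

\begin{IEEEproof}
Let $\z$ be a nonzero codeword. We first show that $\sum_ig_\tau(z_i)\ge0$ for every test.

For a transport test, the first product at position $i$ equals the second product at position $iw$. Since $i\mapsto iw$ is a bijection, the sum is zero.

For the expansion test with index $k$, let $A=\{j:U_{j,0}=0\}$, and let $P$ be the set of positions at which $\chi_{\tau,\iota}=1$. Put
\[
 b_i=\sum_{s\in\Sigma_k}|\one_A(i)-\one_A(is)|-c\one_A(i).
\]
Then $|b_i|\le|\Sigma|$. Also $\sum_ib_i=\partial_kA-c|A|\ge0$, because $|A|\le n/2$. Hence $\sum_{i\in P}b_i\ge-|\Sigma|\min\{|P|,n-|P|\}$, and \eqref{eq:exp} gives
\[
 \sum_ig_\tau(z_i)=\sum_{i\in P}b_i+\frac{|\Sigma|}c\,\partial_kP\ge0.
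\]

It follows that $\sum_if(z_i)\ge n/2-(1/2-\varepsilon)n=\varepsilon n$. The words in $\cR$ act trivially, so $z_i$ is regular unless some $V_{iw}$ vanishes. This happens for at most $\varepsilon n/(8B)$ positions. Therefore
\[
 \omega(\z)\ge\sum_i\bigl(3B+f(z_i)\bigr)-4B\cdot\frac{\varepsilon n}{8B}\ge(3B+\varepsilon/2)n.
\]
\end{IEEEproof}

\subsection{Converse theorem}

The next theorem applies to arbitrary codes.

\begin{theorem}\label{th:conv}
Let $\varepsilon$ be sufficiently small, depending only on the data of Section \ref{sec:groups}, and let $n\ge1/\varepsilon$. If a code $\cC\subseteq\cX^n$ has at least $2^{nR_0}$ words and minimum distance greater than $3Bn$, then there is an $O(\varepsilon)$-model of size $n$.
\end{theorem}

\begin{IEEEproof}
We write $a\approx a'$ if two numbers differ by $O(\varepsilon n)$. For sets it means that the symmetric difference has size $O(\varepsilon n)$, and for permutations that they differ at $O(\varepsilon n)$ points.

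Let $\z$ be the sum of two distinct codewords. In $\omega(\z)-3Bn>0$, a regular position contributes $f(z_i)\le\varepsilon B$, and any other position contributes at most $-B$. Hence
\begin{equation}\label{eq:basic}
 |\{i:z_i\text{ is not regular}\}|<\varepsilon n,\qquad \sum_{i:\,z_i\text{ regular}}f(z_i)>0.
\end{equation}

\medskip\noindent[Step 1: Choice of a reference codeword]

A \emph{cell} is a triple $(i,w,\alpha)$, the location of one data block in a codeword. There are $N=2mn$ cells. For a set $F$ of cells and $\x\in\cC$, let $\cC_F(\x)$ be the set of codewords that agree with $\x$ in all cells of $F$, and put $\mu_F=|\cC_F(\x)|/|\cC|$. Call two codewords \emph{$\tau$-compatible} if $p_\tau$ divides their Hamming distance in each of the $mn$ tags. Let $\theta_{F,\tau}$ be the fraction of $\cC_F(\x)$ that is $\tau$-compatible with $\x$. It is positive, since $\x$ itself is counted.

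For $\x$ uniform on $\cC$, each of the random variables
\begin{equation}\label{eq:rv}
 \frac{2^{-\ell|F'\setminus F|}\mu_F}{\mu_{F\cup F'}},\qquad
 \frac{\mu_F\,\mu_{F'}}{\mu_{F\cup F'}\,\mu_{F\cap F'}},\qquad
 \frac1{r^{mn}\theta_{F,\tau}}
\end{equation}
has mean at most 1. For the first two, write the mean as a sum over the restrictions of codewords to $F\cup F'$, which cancels $\mu_{F\cup F'}$. The first bound holds because a restriction to $F$ has at most $2^{\ell|F'\setminus F|}$ extensions. The second holds because $\mu_F\mu_{F'}/\mu_{F\cap F'}$ is a probability distribution on the pairs of restrictions to $F$ and $F'$ that agree on $F\cap F'$. For the third, apply Lemmas \ref{lem:cw} and \ref{lem:fw} to the $\tau$-compatibility graph on each class $\cC_F(\x)$. They show that the mean of $1/\theta_{F,\tau}$ over the class is at most $r^{mn}$.

There are at most $Q=(N_t+2)4^N$ variables in \eqref{eq:rv}. Their sum has mean at most $Q$, so there is a codeword $\x$ at which all of them are at most $Q$. Fix this $\x$. By \eqref{eq:ell},
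\begin{equation}\label{eq:Q}
 3Q\,2^Nr^{mn}\le2^{\xi\ell n}.
\end{equation}
The function $h(F)=-\ell^{-1}\log\mu_F$ is nondecreasing, and $h(\emptyset)=0$. For all $F,F'$ and $\tau$ we have
\begin{align}
 h(F\cup F')&\le h(F)+|F'\setminus F|+\xi n,\label{eq:h1}\\
 h(F\cup F')+h(F\cap F')&\le h(F)+h(F')+\xi n,\label{eq:h2}\\
 \theta_{F,\tau}&\ge1/(Qr^{mn}).\label{eq:h3}
\end{align}

\medskip\noindent[Step 2: Closed sets pass every test]

Call $F$ \emph{closed} if $h(F)\le(1/2-3\varepsilon)n$ and $h(F\cup U)\ge h(F)+\xi n$ for every set $U$ of at least $\varepsilon n$ cells outside $F$. Write $F_{w,\alpha}=\{i:(i,w,\alpha)\in F\}$. We claim that every closed set satisfies
\begin{align}
 |F_{\iota,0}|+|F_{\iota,1}|&\le n/2+O(\varepsilon n),\label{eq:c1}\\
 |F_{w,\alpha}\cap F_{ws,\alpha'}|&\approx|F_{\iota,\alpha}\cap F_{s,\alpha'}|,\label{eq:c2}\\
 \sum_{s\in\Sigma_k}|F_{\iota,0}\sd F_{s,0}|&\ge c|F_{\iota,0}|-O(\varepsilon n)\qquad(k=1,2),\label{eq:c3}\\
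 F_{\rho,0}&\approx F_{\iota,0}\qquad(\rho\in\cR),\label{eq:c4}
\end{align}
where the indices in \eqref{eq:c2} are those of any transport test.

Fix a test $\tau$. The class $\cC_F(\x)$ has at least $2^{nR_0-\ell h(F)}\ge2^{\varepsilon\ell n}$ words, so $\x$ makes up a fraction at most $2^{-\xi\ell n}$ of it. The fraction that agrees with $\x$ in at least $\varepsilon n$ cells outside $F$ is at most $2^N2^{-\xi\ell n}$. By \eqref{eq:Q} and \eqref{eq:h3}, these two fractions add up to less than $\theta_{F,\tau}$. So there is a codeword $\x'\ne\x$ that is $\tau$-compatible with $\x$, and agrees with $\x$ on $F$ and on fewer than $\varepsilon n$ other cells.

Put $\z=\x+\x'$. At a regular position, the Hamming weight of every tag is a positive multiple of $p_\tau$. Thus all bits $\chi_{\tau,w}$ equal 1, the corresponding bits of the other tests equal 0, and
\[
 f(z_i)=\tfrac12-o_{\iota,0}-o_{\iota,1}+g_\tau(z_i)/\varepsilon .
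\]
By \eqref{eq:basic}, the sum of $g_\tau$ over the regular positions exceeds $-\varepsilon n/2$. For the null test, the sum of $o_{\iota,0}+o_{\iota,1}$ over these positions is less than $n/2$. At all but $2\varepsilon n$ positions, $z_i$ is regular and $o_{w,\alpha}=\one_{F_{w,\alpha}}(i)$ for all $w,\alpha$. Hence the null test gives \eqref{eq:c1}, the transport tests of both signs give \eqref{eq:c2}, and the expansion tests give \eqref{eq:c3}. The definition of regularity gives \eqref{eq:c4}.

\medskip\noindent[Step 3: Construction of closed sets]

Call the cells $(i,\iota,\alpha)$ \emph{base cells}, and identify a set $S$ of base cells with the pair $(S_0,S_1)$ of subsets of $\cI_n$. Let $[S]$ be a set $F\supseteq S$ that minimizes $h(F)-\varepsilon|F|$. By minimality,
\begin{equation}\label{eq:cl}
 h([S])\le h(S)+\varepsilon N,\qquad h([S]\cup U)\ge h([S])+\varepsilon|U|\quad(U\cap[S]=\emptyset).
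\end{equation}
Put $n_1=\lfloor n/2-(4m+5)\varepsilon n\rfloor$, which is at least $2n/5$ for small $\varepsilon$. By \eqref{eq:cl},
\begin{equation}\label{eq:when}
 [S]\text{ is closed whenever }h(S)\le n_1+\varepsilon N+2\xi n.
\end{equation}
Call $S$ \emph{small} if $|S|\le n_1$. By \eqref{eq:h1}, $h(S)\le|S|+\xi n$, so $[S]$ is closed for small $S$.

We show that passing from a small $S$ to $[S]$ adds few base cells. Form $S^*$ by adding $n_1-|S|$ new base cells to the base cells of $[S]$, or all remaining base cells if there are fewer. By \eqref{eq:h1} and \eqref{eq:cl},
\[
 h(S^*)\le h([S])+n_1-|S|+\xi n\le n_1+\varepsilon N+2\xi n.
\]
So $[S^*]$ is closed, and \eqref{eq:c1} gives $|S^*|\le n/2+O(\varepsilon n)<2n$. Therefore all $n_1-|S|$ cells were added, and $[S]$ has at most $|S|+O(\varepsilon n)$ base cells. That is,
\begin{equation}\label{eq:base}
 [S]_{\iota,\alpha}\approx S_\alpha .
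\end{equation}

Next, $F=[S]\cap[S']$ is closed when $S,S'$ are small. The bound on $h(F)$ follows from monotonicity. A set $U$ of at least $\varepsilon n$ cells outside $F$ has a subset $U'$ of at least $\varepsilon n/2$ cells outside one of the two sets, say $[S]$. Applying \eqref{eq:h2} to $[S]$ and $F\cup U'$, and then \eqref{eq:cl}, we get
\[
 h(F\cup U)-h(F)\ge h([S]\cup U')-h([S])-\xi n\ge\varepsilon^2n/2-\xi n\ge\xi n.
\]
Now use \eqref{eq:c2} for this $F$, with $s=\iota$ and $\alpha'=\alpha$. Together with \eqref{eq:base} it gives
\begin{equation}\label{eq:gram}
 |[S]_{w,\alpha}\cap[S']_{w,\alpha}|\approx|S_\alpha\cap S'_\alpha|\qquad\text{for all small }S,S'.
\end{equation}

\medskip\noindent[Step 4: Extraction of the model]

Fix $w,\alpha$. Apply Lemma \ref{lem:perm} to the map $S_\alpha\mapsto[S]_{w,\alpha}$, with $S_{1-\alpha}=\emptyset$. We obtain a permutation $\pi_{w,\alpha}$ such that
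\begin{equation}\label{eq:pi}
 [S]_{w,\alpha}\approx\pi_{w,\alpha}^{-1}(S_\alpha).
\end{equation}
This extends to all small $S$, because \eqref{eq:gram} implies $[S]_{w,\alpha}\approx[S']_{w,\alpha}$ whenever $S_\alpha=S'_\alpha$. By \eqref{eq:base} we may take $\pi_{\iota,\alpha}$ to be the identity.

Put $a=\lfloor n/5\rfloor$. If permutations $\pi,\pi'$ satisfy $|\pi^{-1}(A)\cap\pi'^{-1}(A)|\approx a$ for every $A$ of size $a$, then $\pi\approx\pi'$. Indeed, for a uniform $A$ of this size, a point $i$ lies in the intersection with probability $a/n$ if $\pi(i)=\pi'(i)$, and with probability at most $(a/n)^2$ otherwise.

Take $|A|=a$ and $S=(A,\pi_{s,1}(A))$, which is small. Relation \eqref{eq:c2} for $[S]$, with $\alpha=0$ and $\alpha'=1$, becomes
\[
 |\pi_{w,0}^{-1}(A)\cap\pi_{ws,1}^{-1}(\pi_{s,1}(A))|\approx a .
\]
Hence $\pi_{ws,1}\approx\pi_{s,1}\circ\pi_{w,0}$. The case $s=\iota$ gives $\pi_{w,1}\approx\pi_{w,0}$.

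Define the action by $is=\pi_{s,1}(i)$ for $s\in\Sigma$. The ball $\cW$ is connected by the edges $\{w,ws\}$. By induction on the length of $w$, the permutation $\pi_{w,\alpha}$ agrees with $i\mapsto iw$ outside $O(\varepsilon n)$ points.

Finally take $S=(A,\emptyset)$. By \eqref{eq:c4} and \eqref{eq:pi}, $\pi_{\rho,0}^{-1}(A)\approx A$ for every $A$ of size $a$. So each $\rho\in\cR$ moves $O(\varepsilon n)$ points. By \eqref{eq:c3} and \eqref{eq:pi}, $\partial_kA\ge c|A|-O(\varepsilon n)$ for $|A|\le n_1$. This extends to $|A|\le n/2$ by deleting $O(\varepsilon n)$ points from $A$. Since $A$ and its complement have the same boundary, \eqref{eq:exp} follows with $\eta=O(\varepsilon)$.
\end{IEEEproof}

\subsection{Sizes of models}

Steps 1 and 2 of the next proof are a version of the construction of Kun and Thom \cite{KT}.

\begin{theorem}\label{th:size}
For every $0<\nu<1/2$ there is $\eta>0$ with the following property. If an $\eta$-model of size $n$ exists, then $\Gamma$ has a finite quotient $G$ with
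\[
 (1-\nu)n\le|G|\le n/(1-\nu).
\]
\end{theorem}

\begin{IEEEproof}
We take $\beta>0$ small in terms of $\nu$, and then $\eta/\beta$ small. The constants in $O(\cdot)$ do not depend on $\nu,\beta,\eta$ or $n$.

A \emph{matching} is a set $K\subseteq\cI_n^2$ with at most one element in each row and each column. Let the letters of $\Sigma_1$ act on $\cI_n^2$ diagonally, and put
\[
 \partial K=\sum_{s\in\Sigma_1}|K\sd Ks|=2\sum_{s\in\Sigma_1}|Ks\setminus K|.
\]
The composition $KK'$ consists of the pairs $(x,z)$ with $(x,y)\in K$ and $(y,z)\in K'$ for some $y$. Both $\partial(KK')$ and $\partial(K\cap K')$ are at most $\partial K+\partial K'$. The set $A$ of nonempty rows of $K$ has $|A|=|K|$ and $\partial_1A\le\partial K$. So \eqref{eq:exp} gives
\begin{equation}\label{eq:dich}
 c\min\{|K|,n-|K|\}\le\partial K+\eta n.
\end{equation}

\medskip\noindent[Step 1: Repair of a matching]

We show that if $\partial K\le2\beta n$, then some matching $K'$ has $\partial K'\le\beta n$ and $|K\sd K'|=O(\beta n)$.

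Let $L$ act on functions on $\cI_n^2$ through $\Sigma_1$, and put
\[
 \cE(\phi)=\langle L\phi,\phi\rangle=\sum_{s\in\Sigma_1}\sum_{P\in\cI_n^2}(\phi(P)-\phi(Ps))^2 .
\]
Lift the identity of Lemma \ref{lem:oz} to the free group on $\Sigma_1$. Its two sides then differ by a fixed linear combination of terms $w-w'$, where $w$ and $w'$ have the same image in $\Gamma$. Each $w'w^{-1}$ is a fixed product of conjugates of relators and their inverses, so $w$ and $w'$ agree on all but $O(\eta n)$ points of $\cI_n$. Suppose that $\phi\ge0$ has all row and column sums at most 1. Then $|\langle(w-w')\phi,\phi\rangle|$ is at most the mass of $\phi$ on the exceptional rows and columns, which is $O(\eta n)$. Thus
\begin{equation}\label{eq:gap}
 \|L\phi\|^2\ge\kappa\,\cE(\phi)-O(\eta n).
\end{equation}

Put $\phi_\sigma=e^{-\sigma L}\one_K$ for $\sigma\ge0$. This is an average of indicators of translates of $K$, so \eqref{eq:gap} applies to it. We have $\cE(\phi_0)=\partial K$ and $\frac{d}{d\sigma}\cE(\phi_\sigma)=-2\|L\phi_\sigma\|^2$. Therefore
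\[
 \cE(\phi_\sigma)\le2e^{-2\kappa\sigma}\beta n+O(\eta n),\qquad
 \|\phi_\sigma-\one_K\|^2\le\sigma\int_0^\sigma\|L\phi_{\sigma'}\|^2\,d\sigma'\le\sigma\beta n.
\]
Let $\sigma\ge1$, let $\theta$ be uniform on $[1/2,3/4]$, and put $K_\theta=\{P:\phi_\sigma(P)>\theta\}$. This is a matching. It differs from $K$ only inside the set $D$ on which $|\phi_\sigma-\one_K|\ge1/4$, and $|D|\le16\sigma\beta n$.

An edge $(P,Ps)$ can be cut by $K_\theta$ only if it is cut by $K$ or meets $D$. There are $O(\sigma\beta n)$ such edges, and each is cut with probability at most $4|\phi_\sigma(P)-\phi_\sigma(Ps)|$. By the Cauchy-Schwarz inequality,
\[
 \mathbb E\,\partial K_\theta\le\beta n\cdot O\Bigl(\sqrt{\sigma e^{-2\kappa\sigma}+\sigma\eta/\beta}\Bigr).
\]
This is at most $\beta n$ if $\sigma$ is a large constant and $\eta/\beta$ is small. Some $\theta$ then gives the required $K'$.

\medskip\noindent[Step 2: A finite quotient of $\Gamma$]

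Call a matching \emph{good} if $|K|\ge n/2$ and $\partial K\le\beta n$. By \eqref{eq:dich}, a good matching has size $n-O(\beta n)$. By \eqref{eq:dich} applied to $K\cap K'$, two good matchings satisfy
\begin{equation}\label{eq:alt}
 |K\sd K'|=O(\beta n)\qquad\text{or}\qquad|K\cap K'|=O(\beta n).
\end{equation}
For small $\beta$, the first alternative holds exactly when $|K\sd K'|\le n/2$, and it is an equivalence relation.

The composition of two good matchings has size $n-O(\beta n)$ and boundary at most $2\beta n$. By Step 1 it is within $O(\beta n)$ of a good matching, whose class we take as the product of the two classes. Changing $j$ elements of a factor changes at most $j$ elements of a composition. Hence different choices of representatives or repairs, and the two bracketings of a triple product, give good matchings within $O(\beta n)$ of each other. These are equivalent, so the product is well defined and associative. The diagonal represents the identity, and transposition gives inverses. The classes thus form a finite group.

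For $s\in\Sigma_2$ let $J_s=\{(x,xs):x\in\cI_n\}$. The commutator relations give $\partial J_s=O(\eta n)$, so $J_s$ is good. Let $\bar s$ be its class. If $\rho$ is a relator in the letters of $\Sigma_2$, the corresponding product of classes has a representative within $O(\beta n)$ of $\{(x,x\rho):x\in\cI_n\}$, and hence of the diagonal. So the classes $\bar s$ generate a finite quotient $G$ of $\Gamma$.

\medskip\noindent[Step 3: Upper bound on the order]

In each class $g\in G$ choose a good matching $K_g$ of least boundary and, subject to this, of least size. Let $K,K'$ be the choices for two different classes. Checking one edge at a time, we have
\[
 \partial(K\setminus K')+\partial(K'\setminus K)\le\partial K+\partial K'.
\]
So we may assume $\partial(K\setminus K')\le\partial K$. By \eqref{eq:alt}, $K\setminus K'$ is good and equivalent to $K$. Minimality forces $K\cap K'=\emptyset$. The $K_g$ are therefore disjoint, and $|G|(n-O(\beta n))\le n^2$. For small $\beta$ this gives $|G|\le n/(1-\nu)$.

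\medskip\noindent[Step 4: Lower bound on the order]

Put $A_x=\{y:(x,y)\in\bigcup_gK_g\}$, and let $d_y$ be the number of $x$ with $y\in A_x$. Then
\[
 |A_x|\le|G|,\qquad d_y\le|G|,\qquad\sum_yd_y\ge|G|n/2.
\]
For $s\in\Sigma_2$, the matching $K_gJ_s$ is within $O(\beta n)$ of $K_{g\bar s}$. Summing over $g$ and $s$ gives
\begin{equation}\label{eq:rows}
 \sum_x\partial_2A_x=O(\beta|G|n).
\end{equation}

Suppose that $|G|<(1-\nu)n$, and put $k=\lfloor(1-\nu)n/|G|\rfloor$. Then $n/4\le k|G|\le(1-\nu)n$. Let $A$ be the union of the sets $A_x$ for $k$ independent uniform points $x$. By \eqref{eq:rows}, $\mathbb E\,\partial_2A=O(\beta n)$. Since $kd_y\le n$,
\[
 \mathbb E|A|=\sum_y\bigl(1-(1-d_y/n)^k\bigr)\ge\sum_y\frac{kd_y}{2n}\ge\frac n{16}.
\]
We always have $|A|\le(1-\nu)n$, so $\min\{|A|,n-|A|\}\ge\nu|A|$. Averaging \eqref{eq:exp} now gives $c\nu n/16-\eta n\le O(\beta n)$. This is false for small $\beta$, which proves the lower bound.
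\end{IEEEproof}

\subsection{Proof of the main theorem}\label{sec:proof}

\begin{IEEEproof}[Proof of Theorem \ref{th:main}]
Choose a power $q>2$ of $p$ and $0<\nu<1/2$ such that
\[
 |\log_p(1-2/q)|+|\log_p(1-\nu)|<\gamma .
\]
This fixes $\Gamma$. Take $\eta$ from Theorem \ref{th:size}. Then take $\varepsilon$ so small that Theorem \ref{th:conv} applies and yields an $\eta$-model. This fixes $B$, $\ell$, $t$, $R_0$ and $\omega$. Define $W$ by \eqref{eq:W}, with
\[
 \lambda=\frac{2(\Delta+6t)}\varepsilon,\qquad E_0=3B\lambda+3t .
\]
Let $R\in[R_0,R_0+1]$.

Suppose that $n$ belongs to the geometric progression of Lemma \ref{lem:orders}. By Lemma \ref{lem:zero} and Theorem \ref{th:direct}, there is a linear code with $2^{n(R_0+1)}$ words and minimum distance at least $(3B+\varepsilon/2)n$. Lemma \ref{lem:dist} gives
\[
 E_n\ge\lambda(3B+\varepsilon/2)-3t=E_0+\Delta .
\]

Now suppose that $n\ge1/\varepsilon$, and that some code with at least $2^{nR_0}$ words has minimum distance greater than $3Bn$. By Theorems \ref{th:conv} and \ref{th:size}, $\Gamma$ has a finite quotient $G$ with $|\log_pn-\log_p|G||\le|\log_p(1-\nu)|$. By Lemma \ref{lem:orders}, $\log_pn$ is at distance less than $\gamma$ from an integer. For every other $n\ge1/\varepsilon$ there is thus no such code, and Lemma \ref{lem:dist} gives $E_n\le E_0$.
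\end{IEEEproof}

%%%%%%%%
\section{Further consequences}\label{sec:other}

First, the divergence survives perturbation of the channel and the source.

\begin{corollary}
For suitable finite alphabets there are a nonempty open set of channels and an interval of rates on which $E_n^{\rm c}(R)$ diverges. The same holds for sources and $E_n^{\rm s}(R)$.
\end{corollary}

\begin{IEEEproof}
Take $\Delta=3$ in Theorem \ref{th:main}. If every entry of $W$, or of $P_{XY}$, changes by a factor between $1/2$ and $2$, then the error probability of every code changes by a factor between $2^{-n}$ and $2^n$. So each $E_n$ changes by at most 1.
\end{IEEEproof}

\medskip
Next, let $A_\omega(n,\delta)$ be the largest size of a code in $\cX^n$ with minimum distance greater than $\delta n$.

\begin{corollary}\label{cor:dist}
There are a translation-invariant metric on some $\F_2^t$, with weight $\omega$, and an interval of values $\delta$ such that
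\[
 \limsup_{n\to\infty}\frac1n\log A_\omega(n,\delta)\ge\liminf_{n\to\infty}\frac1n\log A_\omega(n,\delta)+1 .
\]
The same is true if only linear codes are allowed.
\end{corollary}

\begin{IEEEproof}
Take the weight of Section \ref{sec:proof} and $3B\le\delta<3B+\varepsilon/2$. The proof there shows that the limit superior is at least $R_0+1$ for linear codes, and that the limit inferior is at most $R_0$ for arbitrary codes.
\end{IEEEproof}

\medskip
Finally, the optimal rate of a memoryless adversarial channel can itself diverge.

\begin{corollary}
There is a finite arbitrarily varying channel with an additive state constraint for which the largest rate of deterministic codes of length $n$ with maximal error probability at most $1/2$ diverges. Its optimistic and pessimistic capacities differ by at least one bit.
\end{corollary}

\begin{IEEEproof}
Let the state $z\in\cX$ have cost $\omega(z)$, let the total cost be at most $\delta n$, and let the output be the set $\{x,x+z\}$. Two codewords can produce the same output exactly when their distance is at most $\delta n$. The output is determined by the input and the state, so the maximal error probability is 0 or 1. The largest code therefore has $A_\omega(n,\delta)$ words, and Corollary \ref{cor:dist} applies.
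\end{IEEEproof}

%%%%%%%%
\section{Concluding remarks}

When the encoder observes the side information, the optimal error exponent is a limit with a single-letter formula. We have shown that without this access the limit can fail to exist, and that the same happens for the reliability function of a DMC. The definitions by limit superior and by limit inferior are therefore different, and no one expression can describe the best codes at all large lengths.

Our alphabets are very large, and the gap $\Delta$, though arbitrary, is small compared with $E_0$. The theorem does not decide convergence for the binary symmetric channel or for the Hamming metric. It also leaves open how large the ratio of the two limits can be.

\end{document}
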